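\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
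\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ddiv}{div}

\begin{document}

\title{Anticanonical boundaries on globally $+$-regular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generic fibre of a projective globally $+$-regular pair in mixed characteristic is klt log Calabi--Yau up to an arbitrarily small ample divisor. In particular, its anti-log canonical divisor is pseudo-effective. This holds in every dimension and residue characteristic, with no perturbation hypothesis. The proof attaches a divisor to a splitting of the absolute integral closure. As applications, the generic fibre is rationally connected, and it is of Fano type if it is a Mori dream space or if the pair is strongly globally $+$-regular.
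\end{abstract}
\maketitle

\section{Introduction}

A Frobenius splitting of a normal variety $X$ in characteristic $p$ is a section of $(1-p)K_X$. It therefore defines a boundary which makes $X$ a log canonical Calabi--Yau pair. This is the basis of the theorem of Schwede and Smith that globally $F$-regular varieties are of Fano type \cite{SS}. In mixed characteristic, the corresponding class consists of the globally $+$-regular varieties of \cite{BMPSTWW}, those for which every finite cover splits. A splitting of a finite cover $f\colon Y\to X$ is a section of $K_Y-f^*K_X$, and it does not visibly give any section of a multiple of $-K_X$. Nevertheless, \cite[Conjecture 6.17]{BMPSTWW} predicts that globally $+$-regular varieties are of Fano type.

\"Ozavc\i, Patakfalvi, Tucker, Waldron and Xu \cite{OPTWX} gave evidence for this by proving rational chain connectedness when $K_X+\Delta$ is $\Q$-Cartier. They treat threefolds over a DVR of residue characteristic $p>5$. In higher dimension they treat bases with dense closed points, assuming either the non-vanishing conjecture or strong global $+$-regularity. For related results in characteristic $p$, see \cite{KV,JLR}.

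In this paper we construct boundaries. Let $(X,\Delta)$ be a globally $+$-regular pair which is projective over a base of mixed characteristic, as in Setting~\ref{setting}. The base may be a single DVR. Let $(V,\Delta_V)$ be the generic fibre.

\begin{theorem*}[Theorem~\ref{thm:main}]
Suppose that $K_V+\Delta_V$ is $\Q$-Cartier. For every ample $\Q$-divisor $A$ on $V$ there is a $\Q$-divisor $\Gamma\geq0$ such that $(V,\Delta_V+\Gamma)$ is klt and
\[
K_V+\Delta_V+\Gamma\sim_\Q A.
\]
In particular, $-(K_V+\Delta_V)$ is pseudo-effective.
\end{theorem*}

Theorem~\ref{thm:main} also contains a version without the $\Q$-Cartier hypothesis. The conclusion goes beyond rational connectedness, even up to birational equivalence (Remark~\ref{rem:conic}). It gives the conjectured log Fano boundary in two cases.

\begin{theorem*}[Corollary~\ref{cor:fano}]
If $V$ is a $\Q$-factorial Mori dream space, or if $(X,\Delta)$ is strongly globally $+$-regular, then $(V,\Delta_V)$ is of Fano type.
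\end{theorem*}

The second case proves the assertion about the generic fibre in \cite[Conjecture 3.8]{OPTWX}, and it uses only one prime. By contrast, global $F$-regularity of one special fibre does not force the generic fibre to be of Fano type \cite{ST}. We also remove the additional hypotheses from \cite[Theorems 4.4 and 4.7]{OPTWX}.

\begin{theorem*}[Theorem~\ref{thm:rc}]
The variety $V$ is geometrically rationally connected. If $X$ is flat over the base, then every geometric fibre is rationally chain connected.
\end{theorem*}

These results do not settle \cite[Conjecture 6.17]{BMPSTWW}. Our boundaries live on the generic fibre, and for a general globally $+$-regular pair we do not remove the error term $A$.

We now describe the proof. Let $F$ be the function field. After completing the base, a splitting of the absolute integral closure gives an $F$-linear map $\phi\colon\overline F\to F$. For a prime divisor $E$ over $V$, with valuation ring $\sO_E$ and uniformizer $x$, put
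\[
b(E)=\sup\{t\in\Q\mid \phi(x^{-t}\sO_E^+)\subseteq\sO_E\}\leq1.
\]
These numbers replace the coefficients of the divisor of a Frobenius splitting. Theorem~\ref{thm:divisor} says that $-(K+\sum b(E)E)$ behaves like a nef b-divisor. We first use Bhatt's vanishing theorem \cite{Bha} to show that it has non-negative degree on complete intersection curves inside every divisor, on every smooth birational model. We then add up these inequalities and conclude with the Hodge index theorem and the orthogonality estimate of \cite{BDPP}.

The use of top cohomology to exclude positivity of the canonical divisor comes from \cite[Lemmas 4.2 and 4.3]{OPTWX}. The passage to birational models follows \cite[Section 4]{BMPSTWW}. The last step is modelled on the domination principle of pluripotential theory; compare \cite{BFJ}. The Mori dream case follows \cite{GOST}, and the induction in Section~\ref{sec:rc} is that of \cite[Theorem 4.4]{OPTWX}.

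\section{Preliminaries}

\subsection{Conventions}

A pair $(X,\Delta)$ is a normal integral scheme with an effective $\Q$-divisor. If $B$ is any $\Q$-divisor on a normal variety $Y$ with $K_Y+B$ $\Q$-Cartier, then $a(E,Y,B)$ denotes the log discrepancy of a prime divisor $E$ over $Y$. We call $(Y,B)$ \emph{sub-klt} if all these numbers are positive. We write $B_E$ for the coefficient of $E$ in $B$. A projective pair $(V,\Delta)$ is of \emph{Fano type} if there is $\Gamma\geq 0$ such that $(V,\Delta+\Gamma)$ is klt and $-(K_V+\Delta+\Gamma)$ is ample.

We often omit pullbacks by birational morphisms from the notation. The standard results on complex varieties quoted below are used over arbitrary fields of characteristic zero.

\subsection{Globally \texorpdfstring{$+$}{+}-regular varieties}

A pair $(X,\Delta)$ whose closed points have positive residue characteristic is \emph{globally $+$-regular} if $\sO_X\to f_*\sO_Y(\lfloor f^*\Delta\rfloor)$ splits for all finite surjections $f\colon Y\to X$ with $Y$ normal and integral \cite[Definition 6.1]{BMPSTWW}. It is \emph{strongly globally $+$-regular} if for each divisor $D\geq0$ the pair $(X,\Delta+\epsilon D)$ is globally $+$-regular for some rational $\epsilon>0$ \cite[Definition 3.1]{OPTWX}.

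\begin{setting}\label{setting}
Let $Z$ be an integral Noetherian excellent scheme with a dualizing complex, whose function field has characteristic zero. Let $g\colon X\to Z$ be projective with $g_*\sO_X=\sO_Z$, and let $(X,\Delta)$ be globally $+$-regular. Let $(V,\Delta_V)$ be the generic fibre, and assume that $n=\dim V\geq1$.

Fix a closed point $z\in Z$. Put $R=\widehat{\sO}_{Z,z}$ and $K=\operatorname{Frac}R$.
\end{setting}

The ring $(R,\fm)$ is a complete normal local domain of residue characteristic $p>0$. The base change $(X_R,\Delta_R)$ is globally $+$-regular \cite[Corollary 6.9]{BMPSTWW}.

\subsection{Models and vanishing}\label{ss:models}

Let $F$ be the function field of a geometrically integral $K$-variety of dimension $n\geq1$, and fix an algebraic closure $\overline F$. A \emph{$K$-model} is a normal projective $K$-variety with function field $F$. An \emph{$R$-model} is a normal integral projective $R$-scheme with function field $F$. It has dimension $d=\dim R+n$. A prime divisor on it is \emph{vertical} if it does not dominate $\Spec R$. We choose canonical divisors compatibly on all models.

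Any finite collection of $\Q$-Cartier divisors on a $K$-model $Y$ extends to $\Q$-Cartier divisors on a suitable $R$-model with generic fibre $Y$. We may ask that semiample divisors extend to semiample ones, and that given morphisms to projective varieties extend. Indeed, write each divisor as a difference of semiample ones and normalize the closure of $Y$ in a product of projective $R$-schemes. An extension of an effective divisor becomes effective after adding $\ddiv(c)$ for some $0\neq c\in R$.

For a $\Q$-divisor $\cD$ on an $R$-model $\cY$, put
\[
\sO^+_{\cY}(\cD)=\varinjlim_f f_*\sO_{\cY'}(\lfloor f^*\cD\rfloor)\subseteq\overline F,
\]
where $f\colon\cY'\to\cY$ runs over the normalizations in finite subextensions of $\overline F/F$. We use the same notation on $K$-models. If $\cD$ is $\Q$-Cartier, this sheaf is locally free of rank one over $\sO^+_\cY$, and its isomorphism class depends only on the $\Q$-linear equivalence class of $\cD$.

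For a quasi-coherent sheaf $\mathcal F$, write $H^i_\fm(\mathcal F)=H^i(R\Gamma_\fm R\Gamma(\cY,\mathcal F))$. This is cohomology with support in the closed fibre. It vanishes if every coherent subsheaf of $\mathcal F$ has support of dimension less than $i$. Local and Grothendieck duality (see \cite[Section 2]{BMPSTWW}) identify the Matlis dual of $H^d_\fm(\sO^+_\cY(\cD))$ with
\begin{equation}\label{eq:S}
S(\cY,\cD)=\bigl\{\psi\in\operatorname{Hom}_F(\overline F,F)\bigm| \psi(\sO^+_\cY(\cD))\subseteq\sO_\cY(K_\cY)\bigr\}.
\end{equation}

\begin{theorem}[{\cite[Theorems 3.1 and 3.12, Proposition 4.2]{Bha}; see also \cite[Proposition 3.1]{BMPSTWW}}]\label{thm:bhatt}
Let $\cY$ be an $R$-model and $f\colon\cY\to\cT$ a surjective morphism to an integral projective $R$-scheme.
\begin{enumerate}
\item If $\cD$ is $\Q$-Cartier and $f$-semiample, then $R^if_*(\sO^+_\cY(\cD)/p)=0$ for $i>0$.
\item If $f$ is birational and $\cT$ is normal, then $\sO^+_\cT/p\to Rf_*(\sO^+_\cY/p)$ is a quasi-isomorphism.
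\end{enumerate}
\end{theorem}

Part (1) is usually stated for line bundles. The form above follows by passing to a finite cover on which $\cD$ is Cartier.

\begin{corollary}\label{cor:bhatt}
Let $f\colon\cY\to\cT$ be as above.
\begin{enumerate}
\item If $\cD$ is $\Q$-Cartier and $f$-semiample, then $H^i_\fm(\sO_\cY^+(\cD))=0$ for $i>\dim\cT$.
\item If $f$ is birational, $\cT$ is normal and $\cD$ is $\Q$-Cartier on $\cT$, then $S(\cY,f^*\cD)=S(\cT,\cD)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The complex $Rf_*(\sO^+_\cY(\cD)/p)$ is a sheaf supported in dimension at most $\dim\cT-1$. Hence $H^{i-1}_\fm(\sO_\cY^+(\cD)/p)=0$ for $i>\dim\cT$. Thus $p$ acts injectively on $H^i_\fm(\sO^+_\cY(\cD))$. This module is $p$-power torsion, so it is zero.

(2) By Theorem~\ref{thm:bhatt}(2), $p$ acts invertibly on the cone of $\sO^+_\cT(\cD)\to Rf_*\sO^+_\cY(f^*\cD)$. The cone therefore has no cohomology with support in the closed fibre. Now take Matlis duals in degree $d$.
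\end{proof}

\subsection{Big divisors}

In this subsection $Y$ is a smooth projective variety of dimension $n$ over a field of characteristic zero. For a big $\Q$-divisor $\xi$ and a prime divisor $E$ over $Y$, put
\[
\sigma_E(\xi)=\inf\{\ord_E\Gamma\mid 0\leq\Gamma\sim_\Q\xi\}.
\]
For pseudo-effective $L$, put $\sigma_E(L)=\lim_{t\to0^+}\sigma_E(L+tA)$ with $A$ ample. This function is homogeneous, subadditive, invariant under birational pullback, and zero on nef classes \cite[Chapter III]{Nak}. On a normal variety it is defined for $\Q$-Cartier divisors by pulling back to a resolution.

\begin{theorem}[{\cite[Theorem 11.4.11]{Laz}, \cite[Theorem 4.1]{BDPP}}]\label{thm:orth}
Let $\xi$ be a big $\Q$-divisor. For sufficiently divisible $m$, write $\xi=P_m+N_m$ on a log resolution of $|m\xi|$, where $mN_m$ is the fixed part and $P_m$ is semiample. Then
\[
P_m^n\longrightarrow\vol(\xi)\qquad\text{and}\qquad P_m^{n-1}\cdot N_m\longrightarrow0 .
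\]
\end{theorem}

\begin{lemma}\label{lem:member}
Let $(Y,B)$ be sub-klt and let $\xi$ be a big $\Q$-divisor. Suppose that for some $\theta>0$ we have $\sigma_E(\xi)\leq(1-\theta)\,a(E,Y,B)$ for all $E$ over $Y$. Then there is $0\leq\Gamma\sim_\Q\xi$ such that $(Y,B+\Gamma)$ is sub-klt.
\end{lemma}

\begin{proof}
For divisible $m$, let $\mathfrak b_m$ be the base ideal of $|m\xi|$ and let $\mathcal J_m=\mathcal J(\|m\xi\|)$ be the asymptotic multiplier ideal. Subadditivity gives $\mathfrak b_{mk}\subseteq\mathcal J_m^k$ for all $k$, so $\ord_E\mathcal J_m\leq m\sigma_E(\xi)$. By \cite[Theorem 11.2.21]{Laz}, there is a fixed divisor $C\geq0$ with $\mathcal J_m\cdot\sO_Y(-C)\subseteq\mathfrak b_m$ for all large divisible $m$. Choose $\lambda$ such that $\ord_EC\leq\lambda\, a(E,Y,B)$ for all $E$. If moreover $m>\lambda/\theta$, then
\[
\tfrac1m\ord_E\mathfrak b_m\leq\sigma_E(\xi)+\tfrac1m\ord_EC<a(E,Y,B)
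\]
for all $E$. Take $m\Gamma$ to be a general member of $|m\xi|$, with $m\geq2$, and apply Bertini's theorem on a log resolution of $B$ and $\mathfrak b_m$.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $S$ be either $Y$ or a prime divisor on $Y$, with $r=\dim S-1\geq0$. Let $D$ be an $\R$-divisor such that $D\cdot H_1\cdots H_r\cdot S>0$ for some nef classes $H_i$. Then there are a projective birational morphism $Y'\to Y$ from a smooth variety, which is an isomorphism over the generic point of $S$, a surjection $h\colon Y'\to(\PP^1)^r$, and a divisor $H$ on $(\PP^1)^r$, such that $D+h^*H$ is big on the strict transform $S'$ of $S$.
\end{lemma}

\begin{proof}
After perturbing and rescaling, we may assume that the $H_i$ are very ample. Choose a general pencil in each $|H_i|$ and resolve the resulting map to $(\PP^1)^r$. The generic fibre of $S'\to(\PP^1)^r$ is an integral curve on which $D$ has degree $D\cdot H_1\cdots H_r\cdot S>0$. So $D|_{S'}$ is relatively big, and any sufficiently ample $H$ works.
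\end{proof}

\section{The divisor of a splitting}

We keep the notation of Section~\ref{ss:models}.

\subsection{Definitions and basic properties}

\begin{definition}\label{def:splitting}
Let $\phi\colon\overline F\to F$ be an $F$-linear map with $\phi(1)=1$. A $\Q$-divisor $B$ on a $K$-model or $R$-model $Y$ is \emph{admissible} if $\phi(\sO_Y^+(B))\subseteq\sO_Y$. We do not require $B$ to be effective. We call $\phi$ a \emph{bounded splitting} if some $R$-model carries an admissible divisor.

For a prime divisor $E$ on a $K$-model, let $\sO_E$ be its valuation ring, $x$ a uniformizer, and $\sO_E^+$ the integral closure of $\sO_E$ in $\overline F$. Put
\[
b(E)=\sup\{t\in\Q\mid\phi(x^{-t}\sO_E^+)\subseteq\sO_E\}.
\]
\end{definition}

By normality, admissibility can be tested one prime divisor at a time. The condition at $E$ is $\phi(x^{-B_E}\sO_E^+)\subseteq\sO_E$. It holds if $B_E<b(E)$. It implies $B_E\leq b(E)$, and it also implies $B_E<1$, because $\phi(x^{-1})=x^{-1}$. In particular, $b(E)\leq1$.

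Admissibility is preserved by lowering coefficients and by pushing forward along birational contractions. On an $R$-model $\cY$, a divisor $B$ is admissible if and only if $\phi\in S(\cY,K_\cY+B)$.

\begin{proposition}\label{prop:exist}
In Setting~\ref{setting}, the function field of $V_K$ has a bounded splitting for which $\Delta_{V_K}$ is admissible.
\end{proposition}

\begin{proof}
Put $\cY=X_R$. The map $H^d_\fm(\sO_\cY(K_\cY))\to H^d_\fm(\sO_\cY^+(K_\cY+\Delta_R))$ is a filtered colimit of split injections, so it is injective. Its Matlis dual is the evaluation map $S(\cY,K_\cY+\Delta_R)\to H^0(\cY,\sO_\cY)$, $\psi\mapsto\psi(1)$, which is therefore surjective. Take a preimage of $1$.
\end{proof}

For the rest of this section, fix a bounded splitting $\phi$.

\begin{lemma}\label{lem:basic}
Every model carries an admissible divisor. Moreover, let $B$ be a $\Q$-divisor on a $K$-model $Y$ with $K_Y+B$ $\Q$-Cartier.
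\begin{enumerate}
\item Let $\cY$ be an $R$-model with generic fibre $Y$, and let $\cD$ be a $\Q$-divisor on $\cY$ which restricts to $K_Y+B$. Then $B$ is admissible if and only if $c\phi\in S(\cY,\cD)$ for some $0\neq c\in R$.
\item If $B$ is admissible, then so is its crepant pullback to any $K$-model dominating $Y$. In particular, $(Y,B)$ is sub-klt.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with an admissible divisor on some $R$-model, and lower it until its sum with the canonical divisor is Cartier. By Corollary~\ref{cor:bhatt}(2), its crepant pullback to any higher $R$-model is admissible. Pushing forward gives an admissible divisor on every $R$-model, and restricting gives one on every $K$-model.

(1) The condition $c\phi\in S(\cY,\cD)$ says that $\cD-K_\cY-\ddiv(c)$ is admissible. At the non-vertical prime divisors, this is exactly the admissibility of $B$. At the vertical ones it holds for suitable $c$, since we can make the coefficients there at most those of a fixed admissible divisor on $\cY$.

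(2) Extend the birational morphism to $R$-models in such a way that $K_Y+B$ extends to a $\Q$-Cartier divisor. Then apply (1) and Corollary~\ref{cor:bhatt}(2). The last claim holds because admissible divisors have coefficients less than one.
\end{proof}

\subsection{Pseudo-effectivity}

\begin{proposition}\label{prop:psef}
Let $B$ be admissible on a $K$-model $Y$, with $K_Y+B$ $\Q$-Cartier.
\begin{enumerate}
\item Let $h\colon Y\to T$ be a surjection onto a normal projective variety with $\dim T<n$, and let $H$ be $\Q$-Cartier on $T$. Then $K_Y+B+h^*H$ is not $\Q$-linearly equivalent to an effective divisor.
\item The divisor $-(K_Y+B)$ is pseudo-effective.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose otherwise. Extend $h$ to $h\colon\cY\to\cT$ over $R$, and extend $H$ and $K_Y+B$ to $\Q$-Cartier divisors $\cH$ and $\cD$. After adding some $\ddiv(c)$, we see that $\cD+h^*\cH$ is $\Q$-linearly equivalent to an effective divisor. This gives an injection $\sO^+_\cY(-h^*\cH)\to\sO^+_\cY(\cD)$ whose cokernel is supported in dimension less than $d$. It induces a surjection on $H^d_\fm$. The source has no $H^d_\fm$ by Corollary~\ref{cor:bhatt}(1), since $\dim\cT<d$. Hence $S(\cY,\cD)=0$, which contradicts Lemma~\ref{lem:basic}(1).

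(2) By Lemma~\ref{lem:basic}(2) we may assume that $Y$ is smooth. Suppose that $L=-(K_Y+B)$ is not pseudo-effective. We argue as in \cite{BDPP}. Fix an ample divisor $A$. Choose a rational $t>0$ just above the pseudo-effective threshold, so that $\xi=L+tA$ is big and $\vol(\xi)<t^nA^n$. In the notation of Theorem~\ref{thm:orth}, the Khovanskii--Teissier inequality gives
\[
L\cdot P_m^{n-1}\leq P_m^n+N_m\cdot P_m^{n-1}-t\,(A^n)^{1/n}(P_m^n)^{(n-1)/n}.
\]
The right side is negative for large $m$. Apply Lemma~\ref{lem:pencil} to $-L$ on the model carrying $P_m$. We obtain a further model and a surjection $h$ onto $(\PP^1)^{n-1}$ such that $-L+h^*H$ is big. This contradicts (1) for the crepant pullback of $B$.
\end{proof}

\subsection{Restriction to a divisor}

The next proposition is the key step. It says that if $K_Y+B$ is positive on complete intersection curves in $E$, then the coefficient of $E$ can be raised.

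\begin{proposition}\label{prop:key}
Let $Y$ be a smooth $K$-model with $n\geq2$. Let $B$ be an $\R$-divisor with $B_S\leq b(S)$ for all prime divisors $S$ on $Y$, and let $E$ be a prime divisor with $B_E=b(E)$. Then
\[
(K_Y+B)\cdot H_1\cdots H_{n-2}\cdot E\leq0
\]
for all nef classes $H_1,\dots,H_{n-2}$.
\end{proposition}

\begin{proof}
Put $D=K_Y+B$ and suppose that the intersection number is positive. All birational morphisms below are isomorphisms over the generic point of $E$, and we write $E$ for its strict transforms.

\smallskip\noindent
\textbf{Step 1.} We first put $D$ in a convenient form. By Lemma~\ref{lem:pencil}, there are a smooth model $Y_1\to Y$, a surjection $h\colon Y_1\to(\PP^1)^{n-2}$ and a divisor $H$ such that $(D+h^*H)|_E$ is big. Write
\[
D+h^*H=A+M,
\]
where $A$ is a small ample $\R$-divisor and $M$ is a $\Q$-divisor with $M|_E$ big.

Choose $m>0$ with $mM$ integral and a nonzero section $s$ of $\sO_E(mM)$. Let $u_-$ be a section of a sufficiently ample line bundle which does not vanish identically on $E$. By Serre vanishing, $s\cdot u_-|_E$ lifts to a section $u_+$ on $Y_1$.

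Let $Y_2\to Y_1$ be a smooth model on which the ideal $(u_+,u_-)$ becomes invertible. Dividing by it gives sections $u_+',u_-'$ with no common zero, and $u_+'=s\,u_-'$ on $E$. Hence $u_-'$ has no zero on $E$, and $u_+'$ does not vanish identically on $E$.

On $Y_2$ write $A=N+C$, where $N$ is an ample $\R$-divisor and $C\geq0$ is a $\Q$-divisor which is exceptional over $Y_1$. Put $G_+=C+\frac1m\ddiv(u_+')$ and $G_-=\frac1m\ddiv(u_-')$. Fix a rational $\delta>0$ such that $N+\delta E$ is ample.

The divisor $B$ is a limit of admissible $\Q$-divisors with support in a fixed finite set of prime divisors. Indeed, take a finite set containing the components of $B$ and of one admissible divisor, and lower the coefficients of $B$ slightly on this set. Choose such an admissible $B'$ so close to $B$ that $B'_E+\delta>B_E$ and that
\[
N'=N+(B'-B)\qquad\text{and}\qquad N'+\delta E
\]
are ample on $Y_2$. Note that $N'=K_Y+B'+h^*H-M-C$ is a $\Q$-divisor.

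Let $B_2$ be the crepant pullback of $B'$ to $Y_2$. It is admissible. For a suitable $N_1\sim_\Q N'-h^*H$ we have
\begin{equation}\label{eq:form}
K_{Y_2}+B_2=N_1+G_+-G_-,\qquad E\not\subseteq\Supp G_+,\qquad E\cap\Supp G_-=\emptyset.
\end{equation}
We will show that $B_2+\delta E$ is admissible. This gives $b(E)\geq B'_E+\delta>B_E$, a contradiction.

\smallskip\noindent
\textbf{Step 2.} Choose an $R$-model $\cY$ with generic fibre $Y_2$ with the following properties:
\begin{itemize}
\item $h$ extends to $h\colon\cY\to\cT=(\PP^1_R)^{n-2}$;
\item $N_1$ and $N_1+\delta E$ extend to $h$-semiample $\Q$-Cartier divisors $\cN_1$ and $\cN_2$;
\item $G_+$ and $G_-$ extend to effective $\Q$-Cartier divisors $\cG_+$ and $\cG_-$.
\end{itemize}
After adding some $\ddiv(c)$ to $\cN_2$, the divisor $\cE=\cN_2-\cN_1$ is effective. Its components are the closure of $E$ and some vertical divisors. For a $\Q$-Cartier divisor $\cA$ on $\cY$, put
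\[
\cQ(\cA)=\sO^+_\cY(\cA+\cE)/\sO^+_\cY(\cA).
\]
Since $\dim\cT=d-2$, Corollary~\ref{cor:bhatt}(1) gives $H^{d-1}_\fm(\sO_\cY^+(\cN_2))=H^d_\fm(\sO_\cY^+(\cN_1))=0$. Therefore
\begin{equation}\label{eq:van}
H^{d-1}_\fm(\cQ(\cN_1))=0.
\end{equation}

\smallskip\noindent
\textbf{Step 3.} Put $\cD=\cN_1+\cG_+-\cG_-$. We claim that a single nonzero element of $R$ kills $H^{d-1}_\fm(\cQ(\cD))$. Consider the natural maps
\[
\cQ(\cN_1)\xrightarrow{\ \alpha\ }\cQ(\cN_1+\cG_+)\xleftarrow{\ \beta\ }\cQ(\cD).
\]
Let $e,g_+,g_-\in\sO_\cY^+$ be local equations of $\cE,\cG_+,\cG_-$. Locally all three sheaves are $\sO_\cY^+/e$, and $\alpha$ and $\beta$ are multiplication by $g_+$ and $g_-$.

The functor $H^{d-1}_\fm$ is right exact on sheaves supported on $\cE$. By \eqref{eq:van}, it follows that
\[
H^{d-1}_\fm(\cQ(\cN_1+\cG_+))\cong H^{d-1}_\fm(\operatorname{coker}\alpha).
\]
By \eqref{eq:form}, $\operatorname{coker}\alpha$ vanishes at the generic point of $E$. Choose $0\neq c_1\in R$ with $\ddiv(c_1)\geq\cE$ along the vertical components of $\cE$. Then $c_1\cdot\operatorname{coker}\alpha$ vanishes at all points of codimension at most one, so it has no $H^{d-1}_\fm$. Multiplication by $c_1$ on $\operatorname{coker}\alpha$ factors through this subsheaf. Hence $c_1$ kills $H^{d-1}_\fm(\cQ(\cN_1+\cG_+))$.

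By \eqref{eq:form}, the supports of $\cE$ and $\cG_-$ do not meet in the generic fibre. So some $0\neq c_2\in R$ lies in the ideal $(e,g_-)$ on every chart. This element kills the kernel and the cokernel of $\beta$. Thus $c_1c_2^2$ kills $H^{d-1}_\fm(\cQ(\cD))$, as claimed.

\smallskip\noindent
\textbf{Step 4.} Taking Matlis duals in the long exact sequence which defines $\cQ(\cD)$, and using \eqref{eq:S}, we get an exact sequence
\[
0\longrightarrow S(\cY,\cD+\cE)\longrightarrow S(\cY,\cD)\longrightarrow H^{d-1}_\fm(\cQ(\cD))^\vee.
\]
Since $B_2$ is admissible, $c\phi\in S(\cY,\cD)$ for some $0\neq c\in R$. By Step 3, we have $cc_1c_2^2\phi\in S(\cY,\cD+\cE)$. The divisor $\cD+\cE$ restricts to $K_{Y_2}+B_2+\delta E$. Hence $B_2+\delta E$ is admissible by Lemma~\ref{lem:basic}(1).
\end{proof}

\subsection{Asymptotic multiplicities}

\begin{theorem}\label{thm:divisor}
Let $B$ be admissible on a $K$-model $Y$, with $K_Y+B$ $\Q$-Cartier. Then $L=-(K_Y+B)$ is pseudo-effective, and for every prime divisor $E$ over $Y$ we have
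\[
\sigma_E(L)\leq a(E,Y,B)-1+b(E)\leq a(E,Y,B).
\]
\end{theorem}

\begin{proof}
Pseudo-effectivity is Proposition~\ref{prop:psef}(2), and the second inequality says that $b(E)\leq1$. By Lemma~\ref{lem:basic}(2) we may assume that $Y$ is smooth and that $E$ lies on $Y$. We must show that $B_E+\sigma_E(L)\leq b(E)$. If $n=1$, then $L$ is nef and this is clear. Assume that $n\geq2$.

Fix an ample $\Q$-divisor $A$ on $Y$ and put $\xi=L+A$. Write $\xi=P+N$ on a log resolution $Y'$ of $|m\xi|$, as in Theorem~\ref{thm:orth}. We suppress the index $m$. Let $B'$ be the crepant pullback of $B$ to $Y'$, and put
\[
W=\sum_S\max\{0,\;B'_S+N_S-b(S)\}\,S,
\]
where $S$ runs over the prime divisors of $Y'$. Since $B'$ is admissible, $0\leq W\leq N$.

The $\R$-divisor $B''=B'+N-W$ satisfies $B''_S\leq b(S)$ for all $S$, with equality on the components of $W$. Moreover,
\[
K_{Y'}+B''=-L+N-W=A-P-W.
\]
Apply Proposition~\ref{prop:key} to each component of $W$ and add up. For $0\leq i\leq n-2$ and $\Theta=P^i\cdot A^{n-2-i}$, we obtain
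\[
A\cdot W\cdot\Theta\leq P\cdot W\cdot\Theta+W^2\cdot\Theta.
\]
The Hodge index theorem gives $(W^2\cdot\Theta)(P^2\cdot\Theta)\leq(P\cdot W\cdot\Theta)^2$. Hence the non-negative numbers $w_i=P^i\cdot A^{n-1-i}\cdot W$ satisfy
\begin{equation}\label{eq:rec}
w_i\leq w_{i+1}+\frac{w_{i+1}^2}{P^{i+2}\cdot A^{n-2-i}}\qquad(0\leq i\leq n-2).
\end{equation}

Now let $m\to\infty$. Since $P^n\to\vol(\xi)>0$, the Khovanskii--Teissier inequalities keep the denominators in \eqref{eq:rec} bounded away from zero. By Theorem~\ref{thm:orth}, we have $w_{n-1}\leq P^{n-1}\cdot N\to0$. Descending induction on $i$ gives $w_0\to0$.

On the other hand, $w_0\geq W_E\,(A^{n-1}\cdot E)$, and $A^{n-1}\cdot E$ is a fixed positive number. So $W_E\to0$. Since
\[
B_E+\sigma_E(\xi)\leq B_E+N_E\leq b(E)+W_E,
\]
we get $B_E+\sigma_E(L+A)\leq b(E)$. Letting $A$ tend to zero completes the proof.
\end{proof}

\section{Boundaries on globally \texorpdfstring{$+$}{+}-regular varieties in mixed characteristic}

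\begin{theorem}\label{thm:main}
In Setting~\ref{setting}, the following hold.
\begin{enumerate}
\item Suppose that $K_V+\Delta_V$ is $\Q$-Cartier. Then $-(K_V+\Delta_V)$ is pseudo-effective. For every ample $\Q$-divisor $A$ there is a $\Q$-divisor $\Gamma\geq0$ such that $(V,\Delta_V+\Gamma)$ is klt and $K_V+\Delta_V+\Gamma\sim_\Q A$.
\item In general, let $G$ be an effective ample Cartier divisor whose support contains the singular locus of $V$. For every rational $\epsilon>0$ there is a $\Q$-divisor $\Gamma\geq0$ such that $K_V+\Delta_V+\Gamma-\epsilon G\sim_\Q0$ and $(V,\Delta_V+\Gamma-\epsilon G)$ is sub-klt.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\phi$ from Proposition~\ref{prop:exist}. Let $\pi\colon Y\to V$ be a resolution obtained by blowing up centres over the singular locus. We choose a $\Q$-divisor $B$ on $Y$ with $\pi_*B=\Delta_V$ whose base change to $K$ is admissible. In case (1), take the crepant pullback of $\Delta_V$. In case (2), give the exceptional divisors sufficiently negative coefficients. Both choices work by Lemma~\ref{lem:basic}.

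Put $L=-(K_Y+B)$. Discrepancies, pseudo-effectivity and the numbers $\sigma_E$ are unaffected by extension of the ground field. So Lemma~\ref{lem:basic}(2) and Theorem~\ref{thm:divisor} show that $(Y,B)$ is sub-klt, that $L$ is pseudo-effective, and that $\sigma_E(L)\leq a(E,Y,B)$ for all $E$ over $Y$.

In case (1), put $A_Y=\pi^*A$. In case (2), put $A_Y=\epsilon(\pi^*G-C)$, where $C\geq0$ is a small exceptional $\Q$-divisor chosen so that $A_Y$ is ample and effective. In both cases $\xi=L+A_Y$ is big. Also $A_Y+\theta L$ is nef for some rational $0<\theta<1$; in case (1) this uses that $L$ is pulled back from $V$. Writing $\xi=(1-\theta)L+(A_Y+\theta L)$, we find
\[
\sigma_E(\xi)\leq(1-\theta)\,a(E,Y,B)\qquad\text{for all }E.
\]
By Lemma~\ref{lem:member}, there is $0\leq\Gamma_Y\sim_\Q\xi$ such that $(Y,B+\Gamma_Y)$ is sub-klt. We have $K_Y+B+\Gamma_Y\sim_\Q A_Y$. Put $\Gamma=\pi_*\Gamma_Y$.

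In case (1), $(Y,B+\Gamma_Y)$ is the crepant pullback of $(V,\Delta_V+\Gamma)$, which is therefore klt. In case (2), $(Y,B+\Gamma_Y-A_Y)$ is sub-klt and $K_Y+B+\Gamma_Y-A_Y\sim_\Q0$. So it is the crepant pullback of $(V,\Delta_V+\Gamma-\epsilon G)$, and the assertion follows.
\end{proof}

\begin{corollary}\label{cor:fano}
In Setting~\ref{setting}, assume that one of the following holds.
\begin{enumerate}
\item $V$ is a $\Q$-factorial Mori dream space.
\item $(X,\Delta)$ is strongly globally $+$-regular.
\end{enumerate}
Then $(V,\Delta_V)$ is of Fano type.
\end{corollary}

\begin{proof}
(1) By Theorem~\ref{thm:main}, $-(K_V+\Delta_V)$ is pseudo-effective. An MMP for this divisor gives a birational contraction to a pair $(V',\Delta')$ with $-(K_{V'}+\Delta')$ semiample. The base change of $\Delta'$ to $K$ is admissible for the splitting of Proposition~\ref{prop:exist}, so $(V',\Delta')$ is klt. Proposition~\ref{prop:psef}(1), applied to the contraction defined by $-(K_{V'}+\Delta')$, shows that this divisor is big.

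Choose a general $0\leq\Gamma'\sim_\Q-(K_{V'}+\Delta')$, and let $(V,\Delta_V+\Gamma)$ be the crepant transform of the klt pair $(V',\Delta'+\Gamma')$. The steps of the MMP are $-(K_V+\Delta_V)$-negative, so $\Gamma\geq0$. The divisor $\Gamma\sim_\Q-(K_V+\Delta_V)$ is big. Write $\Gamma\sim_\Q A+C$ with $A$ ample and $C\geq0$. For small rational $t>0$, the pair $(V,\Delta_V+(1-t)\Gamma+tC)$ is klt, and its anti-log canonical divisor is $\Q$-linearly equivalent to $tA$.

(2) Take $G$ as in Theorem~\ref{thm:main}(2), and let $\overline G$ be its closure in $X$. Choose a rational $\epsilon>0$ such that $(X,\Delta+2\epsilon\overline G)$ is globally $+$-regular. Theorem~\ref{thm:main}(2) for this pair gives $\Gamma\geq0$ such that $(V,\Delta_V+\Gamma+\epsilon G)$ is klt and $K_V+\Delta_V+\Gamma+\epsilon G\sim_\Q0$. Hence $(V,\Delta_V+\Gamma)$ is klt and $-(K_V+\Delta_V+\Gamma)$ is ample.
\end{proof}

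\section{Rational connectedness of the generic fibre}\label{sec:rc}

Call a normal projective geometrically integral $K$-variety $Y$ of positive dimension \emph{split} if its function field has a bounded splitting for which the zero divisor on $Y$ is admissible. This property passes to birational contractions of $Y$. It does not refer to a particular $R$-model, so we need the minimal model program only in characteristic zero.

\begin{lemma}\label{lem:split}
Let $Y$ be split.
\begin{enumerate}
\item There is a projective birational morphism $Y'\to Y$ with $Y'$ split and $\Q$-factorial.
\item If $f\colon Y\to T$ is a morphism to a projective variety of positive dimension with $f_*\sO_Y=\sO_T$, then $T$ is split.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a log resolution of $Y$, with one half of the reduced exceptional divisor as boundary. By \cite[Theorem 1.2]{BCHM}, this pair has a $\Q$-factorial minimal model $\pi\colon Y'\to Y$ over $Y$. Thus $K_{Y'}+\frac12C$ is $\pi$-nef, where $C$ is the reduced exceptional divisor of $\pi$.

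Choose an admissible $B$ supported on $C$. Then $L=-(K_{Y'}+B)$ is pseudo-effective. Let $A$ be ample on $Y$, so that $L+\pi^*A$ is big, and let $0\leq\Gamma\sim_\Q L+\pi^*A$. The divisor $B+\Gamma-\frac12C$ is anti-nef over $Y$ and has effective pushforward. It is effective by the negativity lemma \cite[Lemma 3.39]{KM}. For each component $E$ of $C$, Theorem~\ref{thm:divisor} now gives
\[
b(E)\geq B_E+\sigma_E(L)\geq B_E+\sigma_E(L+\pi^*A)\geq\tfrac12.
\]
Hence the zero divisor on $Y'$ is admissible.

(2) Extend $f$ to a morphism $f\colon\cY\to\cT$ of normal projective models over $R$. Then $f_*\sO_\cY=\sO_\cT$. As in the proof of Lemma~\ref{lem:basic}(1), there is $0\neq c\in R$ with $c\phi(\sO^+_\cY)\subseteq\sO_\cY$. A local section of $\sO_\cT^+$ is a section of $f_*\sO^+_\cY$, so $c\phi$ maps it into $f_*\sO_\cY=\sO_\cT$. Therefore $\phi$ restricts to a bounded splitting $\overline{K(T)}\to K(T)$, for which the zero divisor on $T$ is admissible.
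\end{proof}

\begin{theorem}\label{thm:rc}
In Setting~\ref{setting}, $V$ is geometrically rationally connected. If $g$ is flat, then every geometric fibre of $g$ is rationally chain connected.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:exist}, $V_K$ is split. We show by induction on the dimension that every split variety $Y$ is geometrically rationally connected.

By Lemma~\ref{lem:split}(1) we may assume that $Y$ is $\Q$-factorial. Then $Y$ is klt and $-K_Y$ is pseudo-effective. If $K_Y$ were also pseudo-effective, then $K_Y\equiv0$, and so $K_Y\sim_\Q0$ by \cite[Corollary V.4.9]{Nak}. This contradicts Proposition~\ref{prop:psef}(1) with $T=\Spec K$.

By \cite{BCHM}, a $K_Y$-MMP therefore ends with a Mori fibre space $Y'\to T$. The variety $Y'$ is split. Hence $T$ is a point or is split by Lemma~\ref{lem:split}(2), and it is geometrically rationally connected by induction. The general geometric fibre is a klt Fano variety, so it is rationally connected \cite{Zha}. By \cite{GHS}, $Y'$ is geometrically rationally connected, and hence so is $Y$.

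The last assertion follows because rational chain connectedness specializes in flat proper families \cite[Lemma 2.12]{OPTWX}.
\end{proof}

\begin{remark}\label{rem:conic}
By Lemma~\ref{lem:split}(1) and Proposition~\ref{prop:psef}, the variety $V_K$ is birational to a klt variety with pseudo-effective anticanonical divisor. Koll\'ar \cite{Kol} showed that a general conic bundle over $\PP^2$ with discriminant of large degree has no such model. So the converse of Theorem~\ref{thm:rc} fails even up to birational equivalence: these rationally connected threefolds are not birational to the geometric generic fibre of any pair as in Setting~\ref{setting}.
\end{remark}

\end{document}
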